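\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cPH}{\mathcal{PH}}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\leads}{\rightsquigarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\begin{document}

\title[Mixed center behaviour and robust minimality]{Mixed center behaviour and robust minimality of both strong foliations}
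\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every volume preserving partially hyperbolic diffeomorphism can be deformed into one whose two strong foliations are $C^1$ robustly minimal, which has periodic points of all possible indices, and whose center has no dominated splitting. The center may have any dimension, and the leaves become dense at a polynomial rate. This applies to all partially hyperbolic toral automorphisms. We deduce it from a general statement: when the center is contracting at one periodic point and expanding at another, minimality of both foliations is $C^1$ open and dense away from trapping regions.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism is \textit{transitive} when some forward orbit is dense, and \textit{robustly transitive} when this survives all $C^1$ small perturbations. A partially hyperbolic system can be indecomposable in a much stronger sense: every leaf of a strong foliation may be dense. The foliation is then called \textit{minimal}, and the diffeomorphism is topologically mixing.

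Robustly transitive diffeomorphisms that are not hyperbolic were found by Shub \cite{Sh} and Ma\~n\'e \cite{Ma}, who deformed Anosov automorphisms, and by Bonatti and D\'iaz \cite{BD1}, who used blenders. Pujals and Sambarino \cite{PuSa} showed that a strong foliation is robustly minimal in the examples of Shub and Ma\~n\'e, by means of their SH (\textit{some hyperbolicity}) property. Pi\~neyr\'ua \cite[Theorem A]{Pi} used a saddle version of this property to treat mixed behaviour on the center. He starts from a symmetric hyperbolic matrix in $\mathrm{SL}(n,\Z)$ with a center of dimension $k\geq2$. In its isotopy class he obtains a robustly transitive diffeomorphism with fixed points of $k+1$ different indices and no domination inside the center. He leaves open the minimality of the strong foliations of such maps, and asks for a criterion for its robustness \cite[Question 1]{Pi}.

In this article we replace robust transitivity by robust minimality of both foliations, and the matrix by an arbitrary volume preserving partially hyperbolic diffeomorphism.

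We first fix the terminology. Let $M$ be a closed connected manifold of dimension $d$, with a smooth volume. A $C^1$ diffeomorphism $f$ belongs to $\cPH(M)$ if there are an invariant splitting $TM=E^{ss}\oplus E^c\oplus E^{uu}$ into nonzero bundles, a metric, and continuous functions $\alpha<1<\beta$ such that
\begin{equation}\label{ph}
\|Df\,v^{ss}\|<\alpha(x)<\|Df\,v^c\|<\beta(x)<\|Df\,v^{uu}\|
\end{equation}
for all unit vectors $v^*\in E^*(x)$. The strong foliations are $\cW^{ss}_f$ and $\cW^{uu}_f$, and $\cW^*_f(x,R)$ is the ball of radius $R$ in the leaf of $x$. The \textit{index} of a hyperbolic periodic point is its stable dimension. The point is \textit{center contracting} if its index is $\dim (E^{ss}\oplus E^c)$, and \textit{center expanding} if its index is $\dim E^{ss}$.

\begin{df}
The foliation $\cW^*_f$ is robustly minimal with polynomial rate if there are $C,a>0$ and a neighbourhood $\cV$ of $f$ in $\mathrm{Diff}^1(M)$ such that $\cW^*_g(x,R)$ is $CR^{-a}$-dense in $M$ for all $g\in\cV$, $x\in M$ and $R\geq1$.
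\end{df}

The perturbations $g$ are only $C^1$, and they are never required to preserve volume.

\begin{theoalph}\label{thA}
Let $f_0\in\cPH(M)$ preserve volume and let $k=\dim E^c$. Then $f_0$ is joined by a path in $\cPH(M)$ to a volume preserving $C^\infty$ diffeomorphism $f$, arbitrarily $C^0$ close to $f_0$, such that:
\begin{enumerate}
\item both $\cW^{ss}_f$ and $\cW^{uu}_f$ are robustly minimal with polynomial rate;
\item $f$ has hyperbolic periodic points $p_0,\dots,p_k$ with $\mathrm{index}(p_j)=j+\dim E^{ss}$;
\item for every $g$ that is $C^1$ close to $f$, the bundle $E^c_g$ has no dominated splitting.
\end{enumerate}
If $f_0$ is $C^\infty$ and has a fixed point, and $k\geq2$, the $p_j$ can be taken to be fixed points.
\end{theoalph}

In particular this holds for every $A\in\mathrm{GL}(n,\Z)$ and every partially hyperbolic splitting of $A$. The matrix need not be symmetric, hyperbolic or ergodic, and no iterate is taken. The deformation keeps $\alpha$ and $\beta$ in \eqref{ph}, so for a matrix they can be constants, as in \cite{Pi}.

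Theorem \ref{thA} follows from a result showing that such examples are the rule. A \textit{trapping region} is an open set $V\neq\emptyset,M$ with $f(\overline V)\subset V$. Throughout the article $\cD$ denotes either of the following spaces, with the $C^1$ topology:
\begin{itemize}
\item the interior of the set of $f\in\cPH(M)$ without trapping regions;
\item the set of volume preserving $f\in\cPH(M)$ (the \textit{conservative case}).
\end{itemize}

\begin{theoalph}\label{thB}
Among the $f\in\cD$ having a center contracting periodic point, those for which $\cW^{uu}_f$ is robustly minimal with polynomial rate form an open and dense set. The same holds for center expanding points and $\cW^{ss}_f$.
\end{theoalph}

Thus every diffeomorphism satisfying the conclusion of \cite[Theorem A]{Pi} is a $C^1$ limit of diffeomorphisms with both strong foliations robustly minimal.

Let us compare with what is known. For one dimensional center, Bonatti, D\'iaz and Ures \cite{BDU} obtained one minimal foliation for an open and dense set of robustly transitive maps in dimension three. Derived from Anosov maps of $\T^3$ with two robustly minimal foliations appear in \cite{HUY}. Crovisier and Potrie \cite{CP} proved that, open and densely for one dimensional center, either there is a trapping region, or the map is Anosov, or both foliations are minimal. They also treat the conservative case. Their proof uses \cite{CPS,ACW2} and depends on the center being a line. In any dimension, N\'u\~nez and Rodriguez Hertz \cite{NH} considered generic conservative maps with a center contracting point. They showed that if $\cW^{uu}$ is minimal, then it remains so under conservative perturbations. We use a center contracting point and a chain of blenders as \cite{BDU,NH} do. What has to be added is a way to make \emph{every} leaf reach the stable manifold of that point, and to keep its unstable manifold dense without an invariant volume.

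Both come from the construction of Section \ref{sSH}. It produces, robustly, a point with a uniformly hyperbolic forward orbit on every strong unstable leaf, in the spirit of \cite{PuSa,Pi}. Perturbing on a sparse set that meets all leaves is an idea from \cite{CPS}. Random translations were used to get covering properties in \cite{MY,ACW1}. The expanded and contracted directions are selected by a discounting argument borrowed from mean payoff games, see \cite{ZP}.

We do not know how to remove the hypothesis on periodic points from Theorem \ref{thB}. Already for one dimensional center, the Anosov case is excluded from the corresponding statement of \cite{CP}.

\medskip
\noindent\textbf{Question.} \textit{Can $\cW^{uu}_f$ be $C^1$ robustly minimal if no diffeomorphism near $f$ has a center contracting periodic point?}

\subsection*{Organization of the paper}
Section \ref{sSH} contains the main construction. In Section \ref{sMin} we give a criterion for robust minimality and prove Theorem \ref{thB}. Theorem \ref{thA} is proved in Section \ref{sA}.

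\section{Some hyperbolicity is $C^1$ dense}\label{sSH}

In this section $f\in\cPH(M)$ is $C^\infty$. Such maps are dense in $\cD$, by \cite{Av} in the conservative case. Put $u=\dim E^{uu}$ and $m=d-u\geq2$. Fix a smooth metric and $\mu>\lambda>1$ such that $Df$ expands $E^{uu}$ by more than $\lambda$ and $f^{\pm1}$ are $\mu$-Lipschitz. After rescaling a complement of $E^{uu}$, we may assume that the metric induces the given volume.

We work at a scale $r$, which is chosen last. After rescaling by $1/r$, on bounded sets and uniformly over $M$, the leaves of $\cW^{uu}_f$ converge to parallel planes and any fixed iterate of $f$ approaches an affine map. The symbol $o(1)$ refers to this limit $r\to0$.

\begin{rem}\label{cut}
Let $C,C'\subset\R^d$ be convex bodies with $C\subset\operatorname{int}C'$. A map defined on $C'$ and $C^\infty$ close to the identity agrees on $C$ with a smooth diffeomorphism supported in $C'$ and $C^1$ close to the identity. If the map preserves volume, the extension can be chosen to do so too: cut off, and correct the Jacobian in a connected shell by Moser's method \cite{DM,Av}.
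\end{rem}

\subsection{Two preliminary lemmas}

\begin{lem}\label{signs}
Let $w$ be a real function on the edges of a finite directed multigraph in which every vertex has an outgoing edge. One can keep at least half of the edges leaving each vertex, and find functions $\sigma$ and $\pi$ on the vertices, with values in $\{\pm1\}$ and $\R$, such that every kept edge $e:s\to t$ satisfies
\[
\sigma(t)=\sigma(s),\qquad \sigma(s)\big(w(e)+\pi(t)-\pi(s)\big)\geq0 .
\]
\end{lem}

\begin{proof}
For $0<\nu<1$ the contraction principle gives a function $v_\nu$ such that $v_\nu(s)$ is the lower median of the numbers $w(e)+\nu v_\nu(t)$, over the edges $e:s\to t$ leaving $s$. It satisfies $(1-\nu)|v_\nu|\leq\max|w|$. Take a sequence $\nu\to1$ along which $(1-\nu)v_\nu$ converges to a function $\chi$ and each number $w(e)+\nu v_\nu(t)-v_\nu(s)$ has constant sign. Put $\sigma(s)=1$ if $\chi(s)\geq0$, and $\sigma(s)=-1$ otherwise. Keep the edges with
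\[
\sigma(s)\big(w(e)+\nu v_\nu(t)-v_\nu(s)\big)\geq0 .
\]
They are at least half of those leaving $s$. Multiplying by $1-\nu$ and passing to the limit gives $\sigma(s)(\chi(t)-\chi(s))\geq0$, so $\sigma(t)=\sigma(s)$. Summing around a kept cycle and passing to the limit gives $\sigma\sum w\geq\sigma\sum\chi\geq0$. Hence $\sigma(s)\sum w$ has a minimum over the finite kept paths starting at $s$, the empty one included. Define $\sigma(s)\pi(s)$ to be this minimum.
\end{proof}

\begin{lem}\label{stations}
Fix $c>0$ and put $\rho=cN^{-2}$. For every large $N$ there is an integer $T>2N$, with $T=O(N)$, such that for all small $r$ there is a finite set $\cA\subset M$ with the following properties for every $x\in M$.
\begin{itemize}
\item[(a)] There is at most one pair $(j,a)$, with $0\leq j\leq N$ and $a\in\cA$, such that $f^j(B(x,100r))$ meets $B(a,100r)$.
\item[(b)] There are $z\in\cW^{uu}_f(x,\rho r)$ and $b\in\cA$ such that $d(f^Tz,b)\leq\rho r$ and $d(f^jz,\cA)\geq3r$ for $N<j<T$.
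\end{itemize}
\end{lem}

\begin{proof}
Let $K=400\mu^{2N}$ and $\ell=e^{C_0N}\geq\lambda^N$, with $C_0$ to be chosen. Call two points \emph{aligned} if one lies within $\rho r/2$ of the strong unstable disk of radius $\ell r$ of the other. Let $\cA$ be maximal among the sets that contain no two distinct aligned points and satisfy
\begin{equation}\label{sep}
d(f^ja,b)>Kr\quad\text{for } a,b\in\cA,\ |j|\leq N,\ (j,a)\neq(0,b).
\end{equation}
This gives (a). In rescaled coordinates, a box of diameter $\ell/2$ along the leaves and $\rho/4$ across them contains at most one point of $\cA$. So, for any $D\geq1$ fixed before $r$,
\begin{equation}\label{count}
\#\{a\in\cA: d(a,\cW^{uu}_f(x,D\ell r))\leq Dr\}\leq (CD/\rho)^d,
\end{equation}
where $C$ depends only on $d$.

Consider a leafwise geodesic arc of length $\ell r$ starting at $x$. Suppose that adding its point $a$ to $\cA$ would violate \eqref{sep}. Then either $d(a,f^jb)\leq K\mu^Nr$ for some $b\in\cA$ and $|j|\leq N$, or $d(a,f^ja)\leq K\mu^Nr$ for some $1\leq j\leq N$. By \eqref{count} with $D=K\mu^{2N}$, the first case involves $e^{O(N)}$ pairs $(j,b)$, and each excludes a length $e^{O(N)}r$. In the second case, two solutions $a,a'$ for the same $j$ satisfy $\lambda d(a,a')\leq d(a,a')+2K\mu^Nr$. The total excluded length is therefore $e^{O(N)}r$, with a constant independent of $C_0$. For large $C_0$ some point of the arc is not excluded, and by maximality it is aligned with a point of $\cA$. We conclude that
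\begin{equation}\label{catch}
\text{every disk }\cW^{uu}_f(x,3\ell r)\text{ passes within }\rho r\text{ of }\cA .
\end{equation}

Choose $T=O(N)$ with $T>2N$ and $\lambda^{T-N}\geq\ell$, and put $s_j=3\ell r\lambda^{j-T}$. Let $I$ be a leafwise geodesic arc of length $\rho r/2$ starting at $x$. For $N<j<T-N$, call $z_0\in I$ \emph{bad at time $j$} if $\cW^{uu}_f(f^jz_0,s_j)$ comes within $3r$ of $\cA$. The arc $f^j(I)$ is almost straight, has almost constant speed, and has length at least $\lambda^j\rho r/2$. By \eqref{count}, on a piece of it of length $\ell r$ the bad points occupy a length at most $C\rho^{-d}(r+s_j)$. So the proportion of points that are bad at time $j$ is at most
\[
C\rho^{-d}(r+s_j)\Big(\frac1{\lambda^j\rho r}+\frac1{\ell r}\Big)\leq C'\rho^{-d-1}\lambda^{-N}.
\]
For large $N$ these proportions add up to less than $1$. Take $z_0$ that is never bad. By \eqref{catch} there is $z$ such that $f^Tz\in\cW^{uu}_f(f^Tz_0,3\ell r)$ is within $\rho r$ of $\cA$. Then $f^jz\in\cW^{uu}_f(f^jz_0,s_j)$ for $0\le j\le T$, and $s_0<\rho r/2$. This proves (b) except at the times $T-N\leq j<T$, and these are covered by (a).
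\end{proof}

\subsection{The perturbation}\label{sspert}

Fix a small $\eta>0$ and a finite $\eta$-dense set $\cR\subset \mathrm O(m)$. Cover $M$ by finitely many compact sets $M_l$, each having on a neighbourhood a continuous field of isometries $I^l_x:\R^u\times\R^m\to T_xM$ that send $\R^u$ to $E^{uu}(x)$. Let $S$ be the number of pairs $(l,R)$ with $R\in\cR$. Apply Lemma \ref{stations} with $\rho=\eta/(4SN^2)$, taking $N$ large and then $r$ small.

\subsubsection*{Charts}
For $a\in\cA$ choose $l(a)$ with $a\in M_{l(a)}$. From a fixed finite volume preserving atlas we get, by an affine change, a chart $\psi_a$ with $\psi_a(0)=a$ and $D\psi_a(0)=rI^{l(a)}_a$. We write its coordinates as $(x,y)\in\R^u\times\R^m$. For $b\in\cA$, put $b'=f^{-T}b$, and whenever $I^l_{b'}$ is defined let
\[
H_{b,l}=(I^{l(b)}_b)^{-1}\,Df^T_{b'}\,I^l_{b'}=\begin{pmatrix}A_{b,l}&*\\0&B_{b,l}\end{pmatrix}.
\]
Since $T$ is large, $\|A_{b,l}^{-1}\|$ and $\|B_{b,l}\|\|A_{b,l}^{-1}\|$ are less than $1/10$. Suppose that $f^T(B(a,r))$ meets $B(b,r)$. Then on bounded sets $F_{ab}=\psi_b^{-1}f^T\psi_a$ is $o(1)$-close in $C^\infty$ to the affine map
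\[
\bar F_{ab}(z)=F_{ab}(0)+H_{b,l(a)}z .
\]

\subsubsection*{States, gates and edges}
A \emph{state at $b$} is a triple $s=(b,l,R)$ such that $R\in\cR$ and $H_{b,l}$ is defined. Write $B_{b,l}R=Q_s\Theta_s$, with $Q_s$ orthogonal and $\Theta_s$ upper triangular with positive diagonal. Choose $R_s\in\cR$ within $\eta$ of $Q_s$.

There are at most $S$ states at each $a\in\cA$. To each of them we assign $N^2$ closed balls of radius $\rho/\eta$ in the chart of $a$, its \emph{gates}. The gates have centers $(x_i,0)$ with $|x_i|\leq1/2$, and all centers in one chart are at least $4\rho/\eta$ apart.

Put $\delta=\rho/\lceil100d\mu^T\rceil$ and $Y_n=\delta\Z^m\cap[-n\rho,n\rho]^m$. An \emph{edge} $e$ leaving a state $s$ at $a$ is a pair formed by a gate $i$ of $s$ and a point $y_e\in Y_1$. Lemma \ref{stations}(b), applied at $\psi_a(x_i,y_e)$, gives a point $\psi_a(z_e)$ and a point $b\in\cA$. We have
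\[
z_e=(x_e,y_e+o(1)),\qquad |x_e-x_i|\leq\rho+o(1),\qquad |\bar F_{ab}(z_e)|\leq\rho+o(1).
\]
By (a) and (b), the iterates $1,\dots,T-1$ of $\psi_a(z_e)$ are at distance at least $3r$ from $\cA$. We define the target of $e$ to be the state $t=(b,l(a),R_s)$.

Apply Lemma \ref{signs} successively to the functions $w_j(e)=\log(\Theta_t)_{jj}$, $j=1,\dots,m$. This gives functions $\sigma_j,\pi_j$, and keeps at least $2^{-m}N^2\#Y_1$ edges leaving each state. We discard the other edges. A gate carries at most $\#Y_1$ edges. Hence the gates of each state can be given \emph{colours} $1,2,3$ so that each colour carries at least $2^{-m-2}N^2\#Y_1$ edges. An edge has the colour of its gate.

\subsubsection*{Translations}
Define
\[
L_s=R_s\operatorname{diag}\big(e^{\eta\sigma_j(s)}\big)Q_s^{-1}=\mathrm{Id}+O(\eta).
\]
Fix $s$ and choose $v_i\in Y_4$ for its gates, uniformly and independently. Fix $y'\in Y_3$ and a colour. Since $\#Y_4\leq4^m\#Y_1$, the probability that no pair $(i,y'+v_i)$ is an edge of that colour is at most $\exp(-2^{-3m-2}N^2)$. On the other hand $\#Y_3=e^{O(N)}$. So for large $N$ there is a choice of the $v_i$ that works for all $y'$ and all colours. We fix such a choice for each state.

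An edge $e=(i,y_e)$ leaving $s$ is \emph{available at $y\in\R^m$} if $|L_sy+v_i-y_e|\leq2d\delta$. Rounding $L_sy$ to $Y_3$, we obtain:
\begin{equation}\label{cover}
\begin{gathered}
\text{for every state, every colour and every }|y|\leq2\rho,\text{ some edge of that colour}\\
\text{leaving that state is available at all points within }\delta\text{ of }y.
\end{gathered}
\end{equation}

\subsubsection*{The diffeomorphism $g_0$}
For a gate $i$ of $s$ consider the volume preserving affine map
\[
\Psi_i(x,y)=\big(x_i+(\det L_s)^{-1/u}(x-x_i),\ L_sy+v_i\big).
\]
When the gate is rescaled to the unit ball, $\Psi_i$ is $O(\eta)$-close to the identity. By Remark \ref{cut} there is a volume preserving $h_1$, supported in the gates, that equals $\Psi_i$ on the concentric ball of half the radius. Its $C^1$ distance to the identity tends to $0$ with $\eta$, whatever $N$ and $r$ are.

For each pair $(a,b)$ joined by an edge, let $h_2=F_{ab}^{-1}\bar F_{ab}$ on the set $\{|z|\leq0.8,\ |\bar F_{ab}z|\leq2\}$ of the chart of $a$. Extend it by Remark \ref{cut} with support in $\{|z|\leq0.9,\ |\bar F_{ab}z|\leq3\}$. These convex sets have disjoint images in $M$ by (a), and their margins do not depend on $r$. So $h_2$ is $o(1)$-close to the identity in $C^1$. We put
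\[
g_0=f\circ h_2\circ h_1 .
\]
This smooth diffeomorphism is as $C^1$ close to $f$ as we wish, and it preserves volume if $f$ does. For an edge $e=(i,y_e)$ from $a$ to $b$ define
\[
\Phi_e=\bar F_{ab}\circ\Psi_i,\qquad Z_e=\Psi_i^{-1}\{(x,y):|y-y_e|\leq4d\delta,\ |\bar F_{ab}(x,y)|\leq3/2\}.
\]
From now on we identify subsets of the charts with their images in $M$.

\subsection{An invariant family of plaques}

A \emph{$\theta$-plaque at a state $s$} is the graph, in the corresponding chart, of a $\theta$-Lipschitz map $\gamma$ from the unit ball of $\R^u$ to $\R^m$ with $|\gamma(0)|\leq2\rho$. We call $\gamma(0)$ its \emph{height}. The plaque is \emph{strict} if $\gamma$ is $\theta/2$-Lipschitz and $|\gamma(0)|\leq3\rho/2$. Let $V^\pm_s\subset\R^m$ be spanned by the columns $j$ of $Q_s$ with $\sigma_j(s)=\pm1$, and let $E^+_s=\R^u\times V^+_s$.

\begin{prop}\label{network}
The following properties hold.
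\begin{enumerate}
\item The set $Z_e$ lies in the ball concentric with its gate and four times smaller. Its iterates $1,\dots,T-1$ under $g_0$ meet no gate, and $g_0^T=\Phi_e$ near $Z_e$.
\item There are norms on $\R^d$, one for each state, in which $D\Phi_e$ is, for every edge $e:s\to t$, as close as we wish to a block diagonal map
\[
A_e\oplus B^+_e\oplus B^-_e:\R^u\oplus V^+_s\oplus V^-_s\to\R^u\oplus V^+_t\oplus V^-_t .
\]
Here $A_e$ and $B^+_e$ expand by at least $e^\eta$, and $\|B^-_e\|\leq e^{-\eta}$.
\end{enumerate}
Moreover, for every small $\theta>0$ there is a $C^1$ neighbourhood of $g_0$ whose elements $g$ satisfy:
\begin{enumerate}\setcounter{enumi}{2}
\item If $\gamma$ is a $\theta$-plaque at $s$ and $e:s\to t$ is available at its height, then $g^T(\gamma\cap Z_e)$ contains a strict $\theta$-plaque at $t$, denoted $e\cdot\gamma$.
\item Every disk $\cW^{uu}_g(x,1)$ has an iterate, of uniformly bounded order, that contains a $\theta$-plaque.
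\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $(x,y)\in\Psi_i(Z_e)$. We have $\mu^T|y-y_e|\leq\rho/25$, and so $|A_{b,l(a)}(x-x_e)|\leq1.6$. Hence $|x-x_e|\leq1.6\lambda^{-T}$, and $Z_e$ is within $O(\rho)$ of the center of the gate, whose radius is $\rho/\eta$. Since $E^{uu}$ is expanded at every step, the $f$-orbits of $h_2(x,y)$ and $z_e$ stay $1.8r$-close up to time $T$. So the former avoids the supports of $h_1$ and $h_2$ at the times $1,\dots,T-1$, and (1) follows.

(2) The map $D\Phi_e$ preserves $\R^u$, and on the quotient $\R^m$ it induces
\[
B_{b,l(a)}L_s=Q_t\,\Theta_t\operatorname{diag}\big(e^{\eta\sigma_j(s)}\big)\,Q_s^{-1}.
\]
At $s$ use the coordinates $x$ and $\tau^{-j}e^{\pi_j(s)}(Q_s^{-1}y)_j$, for a small $\tau>0$. In these coordinates $D\Phi_e$ is block upper triangular, and its entries above the diagonal blocks are $O(\tau)$. Its $j$-th scalar diagonal entry is $\exp(w_j(e)+\pi_j(t)-\pi_j(s)+\eta\sigma_j(s))$. We conclude by Lemma \ref{signs}.

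(3) The affine map $\Phi_e$ sends a horizontal plane, at a height where $e$ is available, to a horizontal plane with $|y|\leq\rho+2d\delta\mu^T+o(1)<1.1\rho$. It divides small slopes by at least $3$. The part of $\gamma$ that it sends over the ball of radius $1.2$ lies in $Z_e$. This proves (3) for $g_0$ and for all $\theta\leq\theta_0$, where $\theta_0$ does not depend on $r$. There is room in all these estimates, so (3) also holds for $g$ close to $g_0$.

(4) Consider first a disk $D=\cW^{uu}_{g_0}(x,50r)$. It is tangent to a thin cone around $E^{uu}_f$, so the first $N$ iterates of $f$ expand its chords. By (a), at most one pair $(j,a)$ with $0\le j\leq N$ is such that $f^j(D)$ meets $B(a,3r)$, and the points of $D$ involved form a set of diameter at most $7r$. So $D$ contains a disk $D_0$ of radius $r$ whose iterates $0,\dots,N$ stay at distance at least $3r$ from $\cA$. Then $g_0^N(D_0)=f^N(D_0)$ contains a disk of radius $50r$. Repeating the argument we get disks $D_{n+1}\subset f^N(D_n)$ of the same kind.

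As $D_n\subset f^{nN}(D_0)$, a subsequence converges in $C^1$ to a disk $\cW^{uu}_f(x',r)$, whose iterates $0,\dots,N$ also stay $3r$ away from $\cA$. Take the point $z$ given by (b) at $x'$. The first $T$ preimages of $\cW^{uu}_f(f^Tz,3r/2)$ avoid the supports of $h_1$ and $h_2$. Hence $g_0^T(D_n)$ contains a $\theta_0$-plaque for some $n$. By \eqref{cover} and (3), a further iterate contains a $\theta$-plaque. One more application of (3) gives a plaque that persists when $x$ and $g_0$ are perturbed. Compactness of $M$ ends the proof.
\end{proof}

Let $X_g$ be the set of points $z$ for which there is an infinite path $e_0e_1\dots$ with $g^{nT}z\in Z_{e_n}$ for all $n\geq0$. By \eqref{cover} and (3), \emph{every $\theta$-plaque meets $X_g$}. Gates of different states are disjoint, so by (2) the cones of slope $1$ around $E^+_s$ form an unstable cone field along these orbits. In particular the points with a bi-infinite itinerary for $g_0^T$ form a compact hyperbolic set $\Lambda$. Given a neighbourhood of $\Lambda$, if $g$ is close to $g_0$ then the $g^T$-orbits of points of $X_g$ stay in it after a bounded time.

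\section{Minimality revisited}\label{sMin}

\subsection{A criterion for robust minimality}

We use the following known facts. A subscript $g$ denotes hyperbolic continuation.

\begin{prop}\label{generic}
For $f$ in a residual subset of $\cD$, periodic orbits exist, all of them are hyperbolic, and:
\begin{enumerate}
\item $M$ is the homoclinic class of each periodic orbit. If $\mathrm{index}(O)\leq\mathrm{index}(O')$, then $W^u(O)$ and $W^s(O')$ have a transverse intersection.
\item $W^u(f(p))$ and $W^s(p)$ have a transverse intersection, for each periodic point $p$.
\item The indices of periodic orbits form an interval. If $i$ and $i-1$ are such indices, there are a periodic orbit $O$ of index $i$, a compact disk $\Delta\subset W^u(O)$ of dimension $d-i$, and a hyperbolic set $\Gamma$ of index $i-1$ (a blender), such that every disk $C^1$ close to $\Delta$ meets $W^s_\loc(\Gamma_g)$, for every $g\in\mathrm{Diff}^1(M)$ close to $f$.
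\end{enumerate}
\end{prop}

Item (1) comes from the connecting lemma of \cite{BC} and the Kupka--Smale theorem, and (2) is \cite[Theorem 4]{AC}. For (3) see \cite{ABCDW}, \cite{BD2} and \cite[\S4]{BBD}; for its conservative version see \cite{HHTU} and \cite[\S4]{NH}.

\begin{df}
Let $X_g,Y_g\subset M$ be sets defined for $g$ near $f$. We write $X\leads Y$ at $f$ if there are $C>0$ and a neighbourhood $\cV\subset\mathrm{Diff}^1(M)$ of $f$ such that, for all $g\in\cV$, $x\in X_g$ and $0<\e<1/2$, the set $g^n(B(x,\e))$ meets $Y_g$ for some $0\leq n\leq C|\log\e|$.
\end{df}

This relation is transitive. Indeed, if $g^n(B(x,\e/2))$ contains a point $y\in Y_g$, with $n=O(|\log\e|)$, then $g^n(B(x,\e))$ contains a ball $B(y,\e^{C'})$.

Near a hyperbolic set we fix an invariant unstable cone field. An \emph{unstable disk} is a Lipschitz graph over a ball of the unstable direction, tangent to these cones.

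\begin{lem}\label{hyp}
Let $\Lambda$ be a compact hyperbolic set of a diffeomorphism $f$. There are a neighbourhood $V$ of $\Lambda$, a finite set $\cP$ of hyperbolic periodic orbits with indices among those of $\Lambda$, and $C>0$, such that the following holds for all $g$ close to $f$. If the forward $g$-orbit of $z$ stays in $V$, then every unstable disk of small radius $\e$ centered at $z$ has an iterate, of order at most $C|\log\e|$, that contains an unstable disk of uniform size crossing $W^s_\loc(\cP_g)$.
\end{lem}

\begin{proof}
Let $\Lambda'$ be the maximal invariant set of a small closed neighbourhood of $\Lambda$; it is hyperbolic. Take small $\e_0\gg\e_1>0$ such that unstable disks of radius $\e_0$, centered within $2\e_1$ of a periodic point $p\in\Lambda'$, cross $W^s_\loc(p_g)$. Let $\cP$ be $\e_1$-dense in the set of periodic points of $\Lambda'$. After $O(|\log\e|)$ iterates, all images of our disk contain an unstable disk of radius $\e_0$ around the orbit of $z$. Within a further bounded time two points of this orbit are very close. If $V$ is small and $g$ is close to $f$, the segment between them is $\e_1$-shadowed by a periodic orbit of $f$ in $\Lambda'$. So it comes within $2\e_1$ of $\cP$.
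\end{proof}

\begin{prop}\label{dense}
For $f$ in a residual subset of $\cD$, every periodic orbit $O$ satisfies $M\leads W^s_\loc(O)$ at $f$.
\end{prop}

\begin{proof}
A strong unstable disk of radius $\e$ reaches radius $1$ in time $O(|\log\e|)$. So at the map $g_0$ of Section \ref{sSH} we have $M\leads X$, by Proposition \ref{network}(4). Lemma \ref{hyp}, applied to $g_0^T$, gives a finite set $\cP$ of hyperbolic periodic orbits with $X\leads W^s_\loc(\cP)$. Hence the existence of a finite $\cP$ with $M\leads W^s_\loc(\cP)$ is a dense property in $\cD$. It is open by definition.

Let $f$ have this property and satisfy Proposition \ref{generic}. It suffices to show that $W^s_\loc(O)\leads W^s_\loc(O')$ for any two periodic orbits. By the inclination lemma, an $\e$-ball centered on $W^s_\loc(O_g)$ has an iterate of order $O(|\log\e|)$ that contains a disk $C^1$ close to a prescribed compact disk of $W^u(O_g)$. If $\mathrm{index}(O)\leq\mathrm{index}(O')$, item (1) gives the conclusion. If $O$ is the orbit of index $i$ in item (3), we get $W^s_\loc(O)\leads W^s_\loc(\Gamma)$. By Lemma \ref{hyp} and the previous case, the conclusion follows for any two orbits of indices $i$ and $i-1$. The indices form an interval, so transitivity of $\leads$ ends the proof.
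\end{proof}

\begin{thm}[Robust minimality criterion]\label{crit}
Let $p$ be a center contracting periodic point of $f\in\cPH(M)$, with orbit $O$. Assume that:
\begin{itemize}
\item[(i)] every leaf of $\cW^{uu}_f$ meets $W^s(O)$;
\item[(ii)] $W^u(f(p))$ and $W^s(p)$ have a transverse intersection;
\item[(iii)] $M\leads W^u_\loc(O)$ at $f^{-1}$, where $W^u$ is the unstable manifold for $f$.
\end{itemize}
Then $\cW^{uu}_f$ is robustly minimal with polynomial rate.
\end{thm}

\begin{proof}
The manifold $W^s(O)$ is tangent to $E^{ss}\oplus E^c$, so the intersections in (i) are transverse. By (ii) and the inclination lemma, the manifolds $W^s(p')$ with $p'\in O$ accumulate on one another in the $C^1$ topology. So each of them meets every leaf. By compactness there are $R_0$ and compact disks $D_{p'}\subset W^s(p')$ such that every disk $C^1$ close to some $D_{p'}$ meets every $\cW^{uu}_g(x,R_0)$, for $g$ close to $f$.

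Let $B$ be a ball of radius $\e<1/2$. By (iii) and the inclination lemma, $g^{-n}(B)$ contains such a disk for some $n\leq C|\log\e|$. Thus $g^n(\cW^{uu}_g(g^{-n}x,R_0))$ meets $B$, for every $x$. This set lies in $\cW^{uu}_g(x,R_0\e^{-C'})$, with $C'$ uniform in $g$.
\end{proof}

\subsection{Sending every leaf to an open set}

Conditions (ii) and (iii) are generic in $\cD$. To obtain (i) we perturb a second time, and here the three colours are used.

\begin{prop}\label{reach}
Let $U\subset M$ be open and nonempty. For a dense set of diffeomorphisms in $\cD$, every strong unstable leaf has a forward iterate that meets $U$.
\end{prop}

\begin{proof}
It is enough to approximate a map $g_0\in\cD$ built in Section \ref{sSH}. For $g$ close to $g_0$, extend the expression of $g^T$ on a fixed neighbourhood of $Z_e$ to a diffeomorphism $G_e$ of $\R^d$, uniformly $C^1$ close to $\Phi_e$. Extend plaques to $\theta$-Lipschitz graphs over $\R^u$. Then $e\cdot\gamma$ is the part of $G_e(\gamma)$ over the unit ball. For a path $\omega$ we define $G_\omega$ and $\omega\cdot\gamma$ by composition. We say that $\gamma$ \emph{follows} $\omega$ if each edge is available at the height of the plaque to which it is applied.

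Take $K\geq2$, depending only on $g_0$, that bounds the Lipschitz constants of $G_e^{\pm1}$ and of the graph transforms in the uniform norm. We will let an integer $q$ tend to infinity, and put
\[
q_1=C_1q,\qquad n=C_2q,\qquad \zeta=K^{-2q},\qquad \e=K^{-2q_1}.
\]
The integers $1<C_1<C_2$ are fixed so that $2^{-q_1}\leq K^{-3q}$ and $e^{-\eta n/2}\leq\e^2$. Fix $\kappa>0$ with $e^{5\kappa C_2}<\sqrt2$. Fix $\delta'>0$ so that, for a randomly translated grid of cubes of diameter $\delta$ in $\R^m$, a given point is farther than $\delta'$ from all faces with probability at least $e^{-\kappa}$.

Next choose the norms of Proposition \ref{network}(2), then $\theta<\delta'/4$, and then a neighbourhood $\cV$ of $g_0$, so that the following holds for $g\in\cV$.
\begin{itemize}
\item The maps $G_e$ preserve graphs of slope at most $1$ over $E^+$. On such a graph they expand the $E^+$ coordinate by at least $e^{\eta/2}$, with Jacobian within a factor $e^{\kappa}$ of $|\det A_e\det B^+_e|$.
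\item On a $\theta$-Lipschitz graph $\gamma$ over $\R^u$ they expand $x$ by at least $2$, with Jacobian within a factor $e^\kappa$ of $|\det A_e|$. Moreover $\bigcup_{v\in V^+_s}(\gamma+v)$ is a graph of slope at most $1$ over $E^+_s$.
\item Proposition \ref{network} holds, and so does Lemma \ref{hyp} for $g^T$ and the points of $X_g$, with a finite set $\cP$.
\end{itemize}
By Proposition \ref{generic}(1) and smooth approximation, there is a smooth $g\in\cV\cap\cD$, arbitrarily close to $g_0$, such that the unstable manifold of the $g$-orbit of each point of $\cP_g$ meets $U$. We fix this $g$. The constants $c,C>0$ below may depend on all these choices, but not on $q$.

Take $\delta''>0$ much smaller than $\delta'$. Lemma \ref{hyp} and the inclination lemma give $n_0$ and a compact set $U_0\subset U$ such that
\begin{equation}\label{hit}
\begin{gathered}
\text{in every unstable disk of radius }\delta''\text{ centered on }X_g,\text{ the points that}\\
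\text{enter }U_0\text{ within }n_0\text{ iterates of }g\text{ have volume at least }c.
\end{gathered}
\end{equation}

\begin{claim}\label{prob}
Let $\omega$ be a path of length $q_1$ starting at $s$. Suppose that the graphs $\gamma+v$, $|v|\leq3\e$, are $\theta$-plaques that follow $\omega$. Call $v$ successful if $\gamma+v$ follows a path $\omega'$ of length $n$, extending $\omega$ by edges of colour $1$, such that some point of $\omega'\cdot(\gamma+v)$ enters $U_0$ within $n_0$ iterates. Then the successful $v$ form a proportion at least $ce^{-5\kappa n}$ of the ball $|v|\leq3\e$.
\end{claim}

\begin{proof}
By Fubini's theorem we may fix the $V^-_s$ component of $v$, of norm at most $\e$, and absorb it into $\gamma$. So $v$ ranges in $V^+_s$, with $|v|\leq2\e$. We write $\operatorname{vol}$ for volume in the appropriate dimension; a zero dimensional space has volume $1$.

For each time $q_1\leq j<n$ choose a grid of cubes of diameter $\delta$. For each state, and each cube that meets $\{|y|\leq2\rho\}$, choose by \eqref{cover} an edge of colour $1$ available on the whole cube. Using at every time the edge attached to the current height, we assign to each $v$ one extension $\omega(v)$ of $\omega$. Call $v$ \emph{safe} if $|v|\leq\e$ and all these heights are farther than $\delta'$ from the faces. Choosing the grids one after another by averaging, we can ensure that the safe $v$ form a proportion at least $e^{-\kappa n}$ of the $\e$-ball.

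Fix a path $\omega'$ such that the set $\Sigma$ of safe $v$ with $\omega(v)=\omega'$ is nonempty. Put $J=\prod_{e\in\omega'}|\det B^+_e|$, and let $\Delta$ be the image of $\bigcup_{v\in V^+_s}(\gamma+v)$ under $G_{\omega'}$. For a measurable set $E\subset V^+_s$, let $\widehat E\subset\Delta$ be the part of $\bigcup_{v\in E}G_{\omega'}(\gamma+v)$ where $|x|\leq1$. The two Jacobian estimates and Fubini's theorem give
\begin{equation}\label{jac}
ce^{-2\kappa n}J\operatorname{vol}E\leq\operatorname{vol}\widehat E\leq Ce^{2\kappa n}J\operatorname{vol}E .
\end{equation}
The set $\widehat\Sigma$ is a union of plaques, hence bounded. So $\operatorname{vol}\Sigma\leq Ce^{2\kappa n}/J$.

Take $v\in\Sigma$ and a point $z\in X_g$ in $\omega'\cdot(\gamma+v)$. Let $z'$ belong to the disk of radius $\delta''$ around $z$ in $\Delta$, say $z'\in G_{\omega'}(\gamma+v')$. The preimages of $z$ and $z'$ at time $j$ are $C\delta''e^{-\eta(n-j)/2}$-close. Those of $z$ lie in gates, so those of $z'$ also lie over the unit ball. It follows that $|v-v'|\leq\e$ for large $q$, and that at every time the heights of the two graphs differ by at most $2\theta+C\delta''<\delta'$. Since $v$ is safe, induction on $j$ gives $\omega(v')=\omega'$.

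By \eqref{hit} and \eqref{jac}, the successful $v'$ with $\omega(v')=\omega'$ therefore have volume at least $ce^{-2\kappa n}/J\geq c'e^{-4\kappa n}\operatorname{vol}\Sigma$. These sets are disjoint for different $\omega'$. Adding over $\omega'$ proves the claim.
\end{proof}

Let $\chi:\R^u\to[0,1]$ be smooth, equal to $1$ on $[-1,1]^u$ and supported in $[-2,2]^u$. Consider the random function
\[
\phi(x)=\sum_{\iota\in\Z^u}\chi(x/\zeta-\iota)\,\xi_\iota ,
\]
where the $\xi_\iota$ are independent and uniform in the ball of radius $3\e$ of $\R^m$. We have $\|\phi\|_{C^0}=O(\e)$ and $\|\phi\|_{C^1}=O(\e/\zeta)\to0$.

Fix a strict $\theta$-plaque $\gamma$. For each word in $\{1,2\}^q$, use \eqref{cover} to choose a path $\omega$ of length $q_1$ followed by $\gamma$. Its colours are $3$, then the given word, and then $1,\dots,1$. We make the same choices for as long as two words agree. Since $\e K^{q_1}\to0$, these $2^q$ paths are also followed by every $\theta$-plaque within $O(\e)$ of $\gamma$.

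Let $I_\omega\subset\R^u$ be the projection of $G_\omega^{-1}(\omega\cdot\gamma)$. Its diameter is $O(2^{-q_1})$, which is much smaller than $\zeta$. When $\gamma$ changes by $O(\e)$, it moves by $O(2^{-q_1})$. Two different paths use different gates of one chart at some time at most $q$. So their sets $I_\omega$ are at distance at least $cK^{-q}$, which is much larger than $\zeta$.

For each $\omega$ choose a point $\iota(\omega)\in\Z^u$ nearest to $I_\omega/\zeta$. Condition on all the other $\xi_\iota$, and let $\gamma'$ be $\gamma$ plus their contribution to $\phi$. On the $\zeta/4$-neighbourhood of $I_\omega$ we have $\gamma+\phi=\gamma'+\xi_{\iota(\omega)}$, and therefore
\[
\omega\cdot(\gamma+\phi)=\omega\cdot(\gamma'+\xi_{\iota(\omega)}).
\]
Say that $\phi$ is \emph{good for $\gamma$} if some $\xi_{\iota(\omega)}$ is successful for $\gamma'$ and $\omega$. These are $2^q$ independent trials. By Claim \ref{prob}, the probability that $\phi$ is not good is at most
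\[
(1-ce^{-5\kappa n})^{2^q}\leq\exp(-c\,2^{q/2}).
\]

Let $\mathcal L$ be the family of strict $\theta$-plaques contained in leaves of $\cW^{uu}_g$. Since $g$ is smooth, this foliation has H\"older holonomies \cite{PSW}. So $\mathcal L$ has a $K^{-2n}$-dense subset, for the uniform norm, with $e^{O(q)}$ elements. For large $q$ we can therefore fix one $\phi$ that is good for all of them.

In each gate of colour $3$ we realize the shear $(x,y)\mapsto(x,y+\phi(x))$ as follows. Choose a divergence free vector field on $\R^m$, depending linearly on $v\in\R^m$, that equals $v$ for $|y|\leq\rho/(3\eta)$ and is supported in $|y|\leq\rho/(2\eta)$. Let $\varphi_v$ be its time one map. Put $h(x,y)=(x,\varphi_{\chi_i(x)\phi(x)}(y))$, where $\chi_i$ is a bump function around $x_i$ with the same two radii. Then $h$ preserves volume, is supported in the gates of colour $3$, and equals the shear near their sets $Z_e$. The map $g'=g\circ h$ tends to $g$ in $C^1$ as $q\to\infty$, so it belongs to $\cV\cap\cD$. By Proposition \ref{network}(1), near $Z_e$ the map $(g')^T$ equals $g^T$ if $e$ has colour $1$ or $2$, and $g^T\circ h$ if $e$ has colour $3$.

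Take any leaf of $\cW^{uu}_{g'}$. Some iterate of it contains a $\theta$-plaque $\gamma_0$. Following edges of colour $1$, we get strict plaques $\gamma_j$ that lie in iterates of the leaf and also in $g^{jT}(\gamma_0)$. Their tangent spaces converge to $E^{uu}_g$, so they accumulate on $\mathcal L$. Hence some $\gamma_j$ is within $2K^{-2n}$ of a plaque $\gamma$ for which $\phi$ is good. Let $(x,\gamma(x)+\phi(x))$ be a point whose image along the successful path enters $U_0$. Only the first edge of this path has colour $3$. So $(g')^{nT}(x,\gamma_j(x))$ is within $2K^{-n}$ of that image. For large $q$, uniformly in the leaf, this point enters $U$ within $n_0$ iterates of $g'$.
\end{proof}

\subsection{Proof of Theorem \ref{thB}}

Openness is part of the definition. Let $\mathcal O\subset\cD$ be a nonempty open set of maps with a center contracting periodic point. After shrinking $\mathcal O$, one such point $p$ has a continuation on $\mathcal O$, and it has a neighbourhood $U$ such that every leaf of $\cW^{uu}_g$ through $U$ meets $W^s(p_g)$, for all $g\in\mathcal O$. Proposition \ref{reach} gives an element of $\mathcal O$ that satisfies condition (i) of Theorem \ref{crit}. This condition is open, by transversality and compactness.

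Inversion is a homeomorphism of $\cD$. So we can find $f\in\mathcal O$ satisfying (i), such that Proposition \ref{generic} holds for $f$ and Proposition \ref{dense} holds for $f^{-1}$. Theorem \ref{crit} applies to this $f$. The statement on $\cW^{ss}$ follows by taking inverses. \qed

\medskip
When the center has no domination, one foliation is minimal without any assumption on the indices, as in \cite{BDU}.

\begin{cor}
Let $\mathcal O\subset\cPH(M)$ be an open set of diffeomorphisms with no trapping region and no dominated splitting of the center. For $f$ in an open and dense subset of $\mathcal O$, at least one strong foliation is robustly minimal with polynomial rate.
\end{cor}

\begin{proof}
For generic $f\in\mathcal O$ the manifold is a homoclinic class, hence a Hausdorff limit of periodic orbits. As $E^c$ has no dominated splitting, by \cite{BoB} a small perturbation makes all center exponents of one of these orbits equal. A further one makes them nonzero. The orbit is then center contracting or center expanding, and Theorem \ref{thB} applies.
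\end{proof}

\section{Proof of Theorem \ref{thA}}\label{sA}

We deform $f_0$ near one periodic orbit, keeping it conservative, and then apply Theorem \ref{thB}. Diffeomorphisms that are $C^1$ close to an element of $\cPH(M)$ are joined to it inside $\cPH(M)$. So by Proposition \ref{generic} and \cite{Av} we may assume that $f_0$ is smooth and has a periodic orbit $O$. In the case of the last sentence of the theorem we skip this step, and take for $O$ the given fixed point.

\subsection{Making the center neutral}

For $p\in O$, write the center block of $Df_0(p)$ in polar form $QP$, with $Q$ an isometry and $P$ positive definite. Deform it along $QP^{1-t}$, $0\leq t\leq1$. To keep the determinant constant, multiply the $E^{uu}$ block by a scalar at least $1$ if $\det P\geq1$, and otherwise multiply the $E^{ss}$ block by a scalar at most $1$. Then rotate one of the resulting isometries, until their product along $O$ is the identity or a reflection in a hyperplane. The inequalities \eqref{ph} hold throughout. We write this path as $Df_0(p)\,L_{p,t}$, where $L_{p,0}=\mathrm{Id}$ and $\det L_{p,t}=1$.

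Take a fine subdivision $t_0<\dots<t_n$ of the path, and a volume preserving chart centered at $p$. By Remark \ref{cut}, rescaled, there are conservative diffeomorphisms $h_1,\dots,h_n$, each $C^1$ close to the identity, such that $h_i=L_{p,t_{i-1}}^{-1}L_{p,t_i}$ near $p$. We choose $h_i$ supported in a small ball on which $h_1\circ\dots\circ h_{i-1}=L_{p,t_{i-1}}$.

Introduce the factors of $f_0\circ h_1\circ\dots\circ h_n$ one at a time, by linear homotopies, and do the same at each point of $O$. At every stage, the derivative at a modified point is close to some $Df_0(p)L_{p,t}$. These maps form a compact family that preserves the splitting of $f_0$ and satisfies \eqref{ph}. By the cone criterion the whole isotopy lies in $\cPH(M)$, with the same $\alpha$ and $\beta$, provided the subdivision is fine and the balls are small. Its endpoint $f_1$ is conservative and $C^0$ close to $f_0$. Using Remark \ref{cut} once more, we make $f_1$ linear near $O$ in the charts.

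\subsection{Indices and absence of domination}

On a small center disk through a point of $O$, the return map of $f_1$ is the identity or a reflection. So this disk consists of periodic points whose center eigenvalues are $\pm1$. Choose $2k$ of them on distinct orbits, $p_0,\dots,p_k$ and $q_1,\dots,q_{k-1}$, such that the center derivative of each $q_j$ at its period is the identity. If $O$ is a fixed point and $k\geq2$, the disk contains a segment of fixed points, and we take the $p_j$ there.

By Remark \ref{cut} we can change the derivatives along these orbits slightly and conservatively, correcting determinants along $E^{uu}$. We make $p_j$ hyperbolic with exactly $j$ contracting center eigenvalues. At $q_j$ we arrange that the center eigenvalues in positions $j$ and $j+1$, ordered by modulus, are non real conjugates, and that no other eigenvalue has their modulus. These conditions are $C^1$ open. The one at $q_j$ excludes a dominated splitting of $E^c$ whose weaker bundle has dimension $j$. Hence the resulting conservative map $f_2$, and every map near it, satisfies (2) and (3).

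The point $p_k$ is center contracting and $p_0$ is center expanding. By the conservative case of Theorem \ref{thB}, property (1) holds on an open and dense subset of a conservative neighbourhood of $f_2$. By \cite{Av} this subset contains a $C^\infty$ diffeomorphism $f$. \qed

\end{document}
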